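# Discrete series of homogeneous spaces and shift operators

Claude

*Autonomous unpublished manuscript*

We determine when $L^2(G/H)$ has an irreducible subrepresentation (a *discrete series*), for a real reductive group $G$ and any unimodular algebraic subgroup $H$. This happens exactly when the elliptic elements have nonempty interior in the annihilator $\mathfrak h^\perp$ of $\mathfrak h$. Harris and Oshima [HO] proved that this condition is sufficient. We prove that it is necessary. The subgroup need not be reductive or spherical. Necessity also holds for nonunimodular $H$, with "elliptic" weakened to "having purely imaginary eigenvalues".

For the group itself the criterion is Harish-Chandra's [HC]. For symmetric spaces it is due to Flensted-Jensen [FJ] and Oshima–Matsuki [OM]. For real spherical spaces, sufficiency was proved in [DKKS] and necessity was conjectured in [KKOS1]. For reductive $H$, Kobayashi conjectured both the criterion and that one discrete series forces infinitely many [Ko, Section 3]. The general problem is Question 1 of [HO]. Beyond symmetric spaces, the published nonexistence results that I know concern special classes of spaces; see [Ko, MO]. The paper [KKOS2] reproves the group case by translating a real infinitesimal character along a ray and then off the walls. We follow that plan. However, its main tool, the asymptotic expansion of matrix coefficients, is unavailable for a general $G/H$.

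Our starting point is Cherednik's observation [C] that the Harish-Chandra transform turns multiplication by coordinates into difference operators in the spectral parameter. He proposed to rebuild harmonic analysis on this principle. No explicit transform is known for a general $G/H$, but the principle survives: differential operators with polynomial coefficients shift infinitesimal characters. The key result is that suitable shifts carry point spectrum to point spectrum. There are three ingredients.

a) A reduction of an arbitrary $H$ to Whittaker data twisted by a Weil representation. It is an $L^2$-version of the deformation of Whittaker pairs from [GGS].

b) A proof that the outward shifts do not vanish. It extends Vogan's method of lowest $K$-types [V]. Related arguments appear in [SV] and [MN].

c) A description of the spectral measures through semialgebraic integrals, which controls eigenvalues embedded at thresholds.

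Sections 1–2 contain a), Sections 3–5 contain b), and Sections 6–7 contain c). The Main Theorem is in Section 8.

## 1. Weil data

Let $\mathbf G\subset SL_n$ be a connected reductive group over $\mathbb R$, stable under $\theta(g)={}^tg^{-1}$. Let $G$ be an open subgroup of $\mathbf G(\mathbb R)$, and put $K=G^\theta$, $\|g\|^2=\operatorname{tr}({}^tgg)$. An *algebraic subgroup* of $G$ is an open subgroup of the real points of an algebraic subgroup of $\mathbf G$. The trace form identifies $\mathfrak g$ with its dual.

Let $\mathfrak t$ be the real span of the cocharacters of a $\theta$-stable maximal torus. It is a Euclidean space with a rational structure. The center of the enveloping algebra is $Z=\mathbb C[\mathfrak t_{\mathbb C}]^W$. Put
$$\mathsf W=\langle W,\theta,-1\rangle,\qquad Z^+=\mathbb R[\mathfrak t]^{\mathsf W}.$$
Elements of $Z^+$ are symmetric in unitary representations, and their left and right actions on functions agree. The infinitesimal character $\xi$ of a unitary representation satisfies
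$$\bar\xi=\sigma\xi\ \text{ for some }\sigma\in\mathsf W;\qquad\text{in particular }\operatorname{Re}\xi\perp\operatorname{Im}\xi. \tag{1.1}$$

An *atom* of a unitary representation is a point of $\mathfrak t_{\mathbb C}/\mathsf W$ with a nonzero joint eigenspace for $Z^+$. Only finitely many irreducible representations share an infinitesimal character. So atoms exist if and only if irreducible subrepresentations do.

The *parameter* of $\eta\in\mathfrak g$ is the point of $\mathfrak t_{\mathbb C}/\mathsf W$ given by the semisimple part of $i\eta$. It also satisfies (1.1). We call $\eta$ *weakly elliptic* if its parameter is real, and *elliptic* if it is moreover semisimple.

The letter $F$ denotes finite-dimensional representations of $\mathbf G$, and $F_\nu$ is the irreducible one with extremal weight $\nu$. For a $\mathfrak g$-module $N$, let $N_\lambda$ be its part of generalized infinitesimal character $\lambda$. By Kostant's theorem [K2], the two actions of $Z$ on $N\otimes F$, on the first factor and on the product, factor through the coordinate ring of the image of
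$$\{(\xi,\xi+\nu):\ \xi\in\mathfrak t_{\mathbb C},\ \nu\text{ a weight of }F\} \tag{1.2}$$
in $(\mathfrak t_{\mathbb C}/W)^2$. At most $k_0=|W|^2$ weights contribute at a given point. Hence, if $N$ has an infinitesimal character, the Jordan blocks of any $z\in Z$ on $N\otimes F$ have size at most $k_0$, whatever $F$ is.

**Definition 1.1.** A *datum* $\mathfrak d=(H,\mathbb W,\omega)$ consists of:

- an algebraic subgroup $H\subset G$;
- a real symplectic space $\mathbb W$ and an algebraic homomorphism $H\to Sp(\mathbb W)\ltimes\mathrm{Heis}(\mathbb W)$;
- a unitary representation $\omega$ of $H$ which, on the metaplectic cover, is the Schrödinger–Weil representation times a locally constant character.

Thus $H$ acts on $\mathbb W$ by affine maps, with a moment map $\mu:\mathbb W\to\mathfrak h^*$ of degree at most two, and $d\omega$ is the Weyl quantization of $i\mu$. Using unitary induction, put
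$$\mathcal H(\mathfrak d)=\operatorname{Ind}_H^G\omega,\qquad \mathcal E(\mathfrak d)=\{\eta\in\mathfrak g:\ \eta|_{\mathfrak h}\in\mu(\mathbb W)\}.$$
For $\mathbb W=0$ and $\omega=1$, these are $L^2(G/H)$ and $\mathfrak h^\perp$.

## 2. Reduction to Whittaker data

We use two operations on data.

*Disintegration.* Let $I\subset\mathbb W$ be an isotropic subspace stable under the linear part of $H$. Then $H$ acts on the affine space $B=\mathbb W/I^\perp$. The stabilizer $H_p$ of $p\in B$ acts on the fibre over $p$ modulo $I$, which gives a datum $\mathfrak d_p$ on $I^\perp/I$. Realize $\omega$ on $L^2(B)\otimes\omega_{I^\perp/I}$. The orbits in $B$ are locally closed, so Mackey's theorem gives the first of the formulas
$$\mathcal H(\mathfrak d)=\int^\oplus_{B/H}\mathcal H(\mathfrak d_p),\qquad \mathcal E(\mathfrak d)=\bigcup_{p\in B}\mathcal E(\mathfrak d_p). \tag{2.1}$$
The second holds because translations by $I=T_p^*B$ change $\mu$ by arbitrary elements of the annihilator of $\mathfrak h_p$.

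By repeated disintegration we reach data with no stable isotropic subspace. For such data the unipotent radical of $H$ acts by translations. Indeed, the fixed space of its linear part is then nondegenerate, and the orthogonal complement has no fixed vectors, so it is zero.

*Enlargement.* Let $A\subset G$ be a unipotent group normalized by $H$, such that $A\cap H$ acts by translations. Suppose that $[A,A]\subset A_1\subset A\cap H$, where $A_1$ is normal in $HA$ and acts in $\omega$ by an $HA$-invariant character. We claim that $\operatorname{Ind}_H^{HA}\omega$ defines a datum for the subgroup $HA$, in which $A$ acts by translations.

To see this, induce first from $H\ltimes A_1$ to $H\ltimes A$. The result, $L^2(A/A_1)\otimes\omega$, is the Schrödinger–Weil representation of $T^*(A/A_1)\oplus\mathbb W$. The group $A\cap H$ acts on it on the right, by translations along an isotropic subspace. The required representation is the fibre over the invariant point $0$ in the corresponding disintegration. Enlargement changes neither $\mathcal H(\mathfrak d)$ nor $G\cdot\mathcal E(\mathfrak d)$.

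Let $\delta\in\mathfrak g$ be a rational multiple of a real cocharacter, with eigenspaces $\mathfrak g_c$. Let $P_\delta=G_\delta U_\delta$ be the parabolic subgroup with Lie algebra $\mathfrak g_{\ge0}$, and put $U^2_\delta=\exp\mathfrak g_{\ge2}$. An element $\ell\in\mathfrak g_{-2}$ defines the character $\psi_\ell(\exp Y)=e^{i(\ell,Y)}$ of $U_\delta^2$. A datum is *adapted* to $(\delta,\ell)$ if $U_\delta^2\subset H\subset P_\delta$ and $U_\delta^2$ acts by $\psi_\ell$. Disintegration preserves this property.

**Definition 2.1.** A datum is *basic* if it is adapted to $(h,\ell)$ for an $\mathfrak{sl}_2$-triple $(e,h,\ell)$, possibly zero, and the following hold.

- $H=SU_h$, where $S$ is reductive and centralizes the triple.
- $\mathbb W=\mathbb W_1\oplus\mathbb W_0$, and $S$ acts linearly on each summand.
- $\mathfrak g_1$ acts by linear Hamiltonians, which identify it with $\mathbb W_1$.

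**Theorem 2.2.** *Let $\mathfrak d_0$ be a datum such that $\mathcal H(\mathfrak d_0)$ has an atom $\lambda$. Let $\mathcal N$ be a countable union of closed subvarieties of $\mathfrak t_{\mathbb C}/\mathsf W$ which does not contain all parameters of $\mathcal E(\mathfrak d_0)$. Then there are a parabolic subgroup $P=LU$ and a basic datum $\mathfrak d$ for $L$ such that:*

*a) $\operatorname{Ind}_P^G\mathcal H(\mathfrak d)$ has the atom $\lambda$ and is weakly contained in $\mathcal H(\mathfrak d_0)$;*

*b) $\mathcal N$ does not contain all parameters of $\mathcal E(\mathfrak d)$.*

*Proof.* Call a pair $(P,\mathfrak d)$ *good* if it satisfies a) and b). Enlargement preserves goodness. In a disintegration, some $\mathfrak d_p$ is good. Indeed, the atom persists for a set of $p$ of positive measure, and weak containment holds for almost all $p$. Condition b) holds for almost all $p$ by Fubini's theorem, since $\mathcal E(\mathfrak d)$ is a polynomial image of a vector space.

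Every datum is adapted to $(0,0)$. Among all good pairs and all $(\delta,\ell)$ to which they are adapted, choose one with $\dim L$ minimal, and then with the orbit of $\ell$ of maximal dimension. To simplify notation, write $G$ for $L$. By the graded Jacobson–Morozov theorem, $\delta=h+z$, where $z$ centralizes a triple $(e,h,\ell)$.

Suppose that $z$ is not central. Put $\delta_t=h+tz$. We show that a good datum adapted to $(\delta_t,\ell)$ exists for arbitrarily large $t$.

Let a datum be adapted at some $t>0$. Since $H$ preserves $\psi_\ell$, its image in $G_{\delta_t}$ centralizes $\ell$. So this image lies in $P_{-h}\cap G_{\delta_t}=P_z\cap G_{\delta_t}$. Therefore the datum stays adapted for slightly larger $t$. It remains so until the next of the finitely many values $t_1$ at which a varying eigenvalue of $\delta_t$ equals $0$ or $2$.

Grade $\mathfrak g$ by $\delta_{t_1}$. Disintegrate until the unipotent radical acts by translations. Then enlarge by $A=\exp\mathfrak g_{\ge2}$, with $A_1=\exp\mathfrak g_{>2}$, which acts trivially. The translations by $A$ form an isotropic subspace, and we disintegrate along it. We obtain a good datum adapted to $(\delta_{t_1},\ell+\ell')$, where $\ell'\in\mathfrak g_{-2}$ has only negative $z$-weights.

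We have $\mathfrak g_{-2}=[\mathfrak g_0,\ell]\oplus(\mathfrak g_{-2}\cap\ker\operatorname{ad}e)$. Conjugating successively by elements of $\exp\mathfrak g_0$ of negative $z$-weight, we can therefore achieve $[e,\ell']=0$. The closure of the orbit of $\ell+\ell'$ contains $\ell$, and the Slodowy slice meets the orbit of $\ell$ only at $\ell$. So $\ell'=0$ by maximality, and we have passed $t_1$.

For large $t$ we have $U_z\subset H\subset P_z$, and $U_z$ acts trivially. Then $\mathcal H(\mathfrak d)$ is parabolically induced from a datum for $G_z$ with the same parameters. This contradicts the minimality of $L$.

Thus we may take $\delta=h$. Disintegrate until the unipotent radical acts by translations. The image $S$ of $H$ in $G_h$ lies in the reductive centralizer of the triple. If $S$ were not reductive, [BT] would give a noncentral $z$ centralizing the triple, with $S\subset P_z$. The datum would be adapted to $(h+\epsilon z,\ell)$, which has just been excluded. So $S$ is reductive.

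Finally, enlarge by $A=U_h$, with $A_1=U_h^2$. The translations by $\mathfrak g_1$ span a nondegenerate subspace $\mathbb W_1$, because $(\ell,[\cdot,\cdot])$ is nondegenerate on $\mathfrak g_1$. Choose an $S$-fixed origin at which their Hamiltonians vanish. The resulting datum is basic. ∎

## 3. Lowest types

Fix a basic datum. In Sections 3–5 all Lie algebras and vector spaces attached to it are complexified. Put $\mathfrak n=\mathfrak g_{\ge1}$ and $\mathsf U=\exp\mathfrak n$, so that $\mathfrak h=\mathfrak s+\mathfrak n$. Let $\mathcal A(\mathbb W)$ be the Weyl algebra, and put
$$\mathcal R=U(\mathfrak g)\otimes\mathcal A(\mathbb W),\qquad j(Y)=Y+d\omega(Y)\in\mathcal R\quad(Y\in\mathfrak h).$$
Thus $j(Y)=Y-\psi(Y)$ on $\mathfrak g_{\ge2}$, where $\psi=-i(\ell,\cdot)$.

Let $\mathcal M$ be the category of $\mathcal R$-modules on which $j(\mathfrak n)$ is locally nilpotent and $j(\mathfrak s)$ is locally finite and semisimple, with rational weights. Put $\operatorname{Wh}N=N^{j(\mathfrak n)}$. The *types* of $N$ are the highest weights of $\mathfrak s$ in $\operatorname{Wh}N$.

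Filter $N\in\mathcal M$ by the degree of the polynomial map $n\mapsto nv$ on $\mathsf U$, where the coordinates on $\mathfrak g_k$ have degree $k$. The next lemma is a form of Skryabin's theorem [Sk].

**Lemma 3.1.** *One has $\operatorname{gr}N=\mathbb C[\mathsf U]\otimes\operatorname{Wh}N$. An element $Y\in\mathfrak g_k$ raises the degree by at most $2-k$, and acts on $\operatorname{gr}N$ by the function $\psi(\operatorname{Ad}_nY)$. The space $\mathbb W_1$ acts by the linear functions on $\mathsf U/\exp\mathfrak g_{\ge2}$. Consequently $\operatorname{Wh}$ is exact, and $\operatorname{Wh}(N\otimes F)\cong\operatorname{Wh}N\otimes F$ under $\mathfrak s$.*

*Proof.* The top-degree part of $nv$ takes values in $\operatorname{Wh}N$, which embeds $\operatorname{gr}N$ in $\mathbb C[\mathsf U]\otimes\operatorname{Wh}N$. Now use $n(Yv)=(\operatorname{Ad}_nY)nv$, and replace the components $Y'\in\mathfrak g_{\ge2}$ of $\operatorname{Ad}_nY$ by $j(Y')+\psi(Y')$. Only the term $\psi(\operatorname{Ad}_nY)\,nv$ contributes in top degree. The same computation applies to $\mathbb W_1$.

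The functions obtained are homogeneous. Their differentials span the cotangent space at $1$, because $\operatorname{ad}\ell$ is injective on $\mathfrak n$. So they generate $\mathbb C[\mathsf U]$, and the embedding is onto. In particular $H^1(\mathfrak n,N)=0$. For the last claim, filter $F$ by the eigenvalues of $h$. ∎

Put
$$\mathfrak z=\ker\operatorname{ad}\ell,\qquad \mathfrak q=\mathfrak z/\mathfrak s\oplus\mathbb W_0 .$$
Then $\mathfrak q$ is a self-dual $\mathfrak s$-module. Let $\mathfrak t_{\mathfrak s}\subset\mathfrak t$ be the real span of the cocharacters of a maximal torus of $S$, and fix a dominant $\gamma\in\mathfrak t_{\mathfrak s}$. The superscripts $+,0,-$ refer to the sign of $\gamma$, and $\rho(\cdot)$ is the half-sum of weights. The Levi subalgebra $\mathfrak m=\mathfrak g^0$ carries the basic datum $(\ell,\mathfrak s^0,\mathbb W^0)$, whose module "$\mathfrak q$" is $\mathfrak q^0$. The functor
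$$J(N)=H_*(\mathfrak g^+\oplus\mathbb W^+,N)\otimes\mathbb C_{-\rho(\mathfrak g^+)}$$
takes values in the category $\mathcal M$ of that datum. We use two of its properties.

- By [CO], $Z$ acts on $J(N)$ through the inclusion $Z\subset Z(\mathfrak m)$.
- Filtering $F$ by the eigenspaces $F^a$ of $\gamma$ gives long exact sequences which assemble $J(N\otimes F)$ from the modules $J(N)\otimes F^a$.

**Proposition 3.2.** *A finite chain of functorial $\mathfrak s^0$-equivariant spectral sequences leads from*
$$H_*(\mathfrak s^+,\operatorname{Wh}N)\otimes\Lambda\mathfrak q^+\otimes\mathbb C_{-\rho(\mathfrak s^+)-\rho(\mathfrak q^+)}$$
*to $\operatorname{Wh}J(N)$. The term $H_{\rm top}\otimes\Lambda^0$ maps naturally to $\operatorname{Wh}J(N)$ by the edge map.*

*Proof.* By Lemma 3.1, a basis of $\mathbb W_1^+$ is a regular sequence on $N$. So $J(N)$ is the homology of $\mathfrak g^+\oplus\mathbb W_0^+$ with coefficients in $N'=N/\mathbb W_1^+N$. Moreover,
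$$\operatorname{gr}N'=\mathbb C[\mathsf U']\otimes\operatorname{Wh}N,\qquad \mathsf U'=\exp(\mathfrak g_1^0+\mathfrak g_1^++\mathfrak g_{\ge2}).$$
On $N'$, the elements of $\mathfrak h^+$ act as they would after twisting by $\mathbb W_1$. So an element of $\mathfrak h^+\cap\mathfrak g_k$ has degree $-k$.

Filter the standard complex as follows. An exterior generator from $\mathfrak g_k$ has degree $-k$ if it lies in $\mathfrak h^+$, and degree $2-k$ otherwise. The generators from $\mathbb W_0^+$ have degree $0$. This filtration is exhaustive and bounded below. The graded complex is the standard complex of $\mathfrak h^+\oplus\mathbb W_0^+$ with coefficients in the Koszul complex of the functions $\psi(\operatorname{Ad}_nY)$ on $\mathsf U'$, for $Y\in\mathfrak g^+/\mathfrak h^+$.

These functions vanish on $\mathsf U^{\ge0}=\exp(\mathfrak n^0+\mathfrak n^+)$. Their differentials at $1$ span its conormal space $(\mathfrak g_{\ge2}^-)^*$, and the kernel of the map $Y\mapsto d\psi(\operatorname{Ad}_nY)|_{n=1}$ is $(\mathfrak z/\mathfrak s)^+$. By homogeneity they generate the ideal of $\mathsf U^{\ge0}$. So the Koszul homology is the space of sections of the homogeneous bundle on $\mathsf U^{\ge0}$ with fibre $\Lambda(\mathfrak z/\mathfrak s)^+\otimes\operatorname{Wh}N$. By the Poincaré lemma, its $\mathfrak n^+$-homology lies in top degree. Taking $\mathfrak n^0$-invariants then returns the fibre, tensored with $\det\mathfrak n^+$.

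It remains to take the homology of $\mathfrak s^+\oplus\mathbb W_0^+$. The quadratic Hamiltonians of $\mathfrak s^+$ on $\mathbb W_0$ lie in $\mathbb W_0^+\mathcal A(\mathbb W_0)$. Hence $\mathfrak s^+\oplus\mathbb W_0^+$ and $j(\mathfrak s^+)\ltimes\mathbb W_0^+$ generate the same right ideal in $U(\mathfrak s^+)\otimes\mathcal A(\mathbb W_0)$. Both homologies are Tor groups of the quotient by this ideal, so they agree. Now apply the Hochschild–Serre sequence of the subalgebra $j(\mathfrak s^+)$, refined by the weights of $\gamma$.

Finally we compute the twist. The action of $\mathfrak s^0$ defined by the datum of $\mathfrak m$ differs from the action on the complex by $-\rho(\mathfrak g^+)-\rho(\mathbb W^+)$. As $\mathfrak s$-modules, $\mathfrak g\cong\mathfrak z\oplus\mathfrak g_{\ge1}\oplus\mathfrak g_{\ge2}$. Therefore
$$2\rho(\mathfrak n^+)-\rho(\mathfrak g^+)-\rho(\mathbb W^+)=-\rho(\mathfrak s^+)-\rho(\mathfrak q^+). \tag{3.1}$$
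∎

By Kostant's description of $H_*(\mathfrak s^+,\cdot)$ [K1], a type $\kappa$ of $J(N)$ can only come from a type $\tau'$ of $N$ with
$$w(\tau'+\rho_{\mathfrak s})=\kappa+\rho_{\mathfrak s^0}+\rho(\mathfrak q^+)-Q, \tag{3.2}$$
where $w\in W_{\mathfrak s}$ and $Q$ is a weight of $\Lambda\mathfrak q^+$.

Let $\Delta=\sum[0,\frac12]\epsilon$, the sum being over the weights $\epsilon$ of $\mathfrak q$ with multiplicities. The face of this zonotope on which $\gamma$ is maximal is $\rho(\mathfrak q^+)+\Delta^0$, where $\Delta^0$ is the zonotope of $\mathfrak q^0$. For a dominant $\tau$, write
$$\tau+\rho_{\mathfrak s}=\gamma(\tau)+d,\qquad \|\tau\|=|\gamma(\tau)|,$$
where $d$ is the point of $\Delta$ nearest to $\tau+\rho_{\mathfrak s}$. Then $\gamma(\tau)$ is dominant, and $d$ lies on the face defined by $\gamma(\tau)$. Also $\|\tau\|\ge\|0\|$, and for every $\gamma$,
$$(\tau+\rho_{\mathfrak s}-\rho(\mathfrak q^+),\gamma)\le\|\tau\|\,|\gamma|. \tag{3.3}$$

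**Proposition 3.3.** *a) Suppose that $\|\tau'\|\ge\|\tau\|$ for all types $\tau'$ of $N$. Take $\gamma=\gamma(\tau)$, and define $\tau^\sharp$ by $\tau^\sharp+\rho_{\mathfrak s^0}=\tau+\rho_{\mathfrak s}-\rho(\mathfrak q^+)$. Then the edge map is an isomorphism*
$$\operatorname{Hom}(\tau,\operatorname{Wh}N)\cong\operatorname{Hom}(\tau^\sharp,\operatorname{Wh}J(N)).$$
*The element $\gamma\in\mathfrak m$ acts on this part by $|\gamma|^2$.*

*b) Let $P=\mathcal R\otimes_{U(j\mathfrak h)}\tau_0$, with $\mathfrak n$ acting trivially on $\tau_0$. For any dominant $\gamma$, the eigenvalues of $\gamma$ on $J(P)$ are at most $\|\tau_0\||\gamma|$.*

*Proof.* a) For $\kappa=\tau^\sharp$, equation (3.2) reads $w(\tau'+\rho_{\mathfrak s})=\gamma+(d-Q)$. The point $d-Q$ belongs to $\Delta$. If $Q\ne0$, it is off the face defined by $\gamma$, so it is not the point of $\Delta$ nearest to $\gamma+d-Q$. Then $\|\tau'\|<|\gamma|$, which is excluded. Hence $Q=0$, $w=1$, $\tau'=\tau$, and only the edge term contributes. The eigenvalue is $(\gamma+d-\rho(\mathfrak q^+),\gamma)=|\gamma|^2$.

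b) Filter by the degree in $\mathfrak g$. Then $\operatorname{gr}P=S(\mathfrak g/\mathfrak h)\otimes\mathcal A(\mathbb W)\otimes\tau_0$. The homology of the graded complex is
$$\Lambda\mathfrak h^+\otimes S(\mathfrak g/(\mathfrak h+\mathfrak g^+))\otimes\mathcal A(\mathbb W)/\mathbb W^+\mathcal A(\mathbb W)\otimes\tau_0 .$$
Its weights are at most $(\tau_0+2\rho(\mathfrak h^+),\gamma)$. Apply (3.1) and (3.3). ∎

## 4. Raising

**Lemma 4.1.** *Let $V\in\mathcal M$ be irreducible, with infinitesimal character $y\in\mathfrak t$ and with a type $\tau_0$ of norm zero. If $t>0$ and $ty$ is integral, then $N=(V\otimes F_{ty})_{(1+t)y}$ has a type of norm zero.*

*Proof.* The points $y$ and $(1+t)y$ lie in the same facet. So this translation functor is an equivalence [BG], and $N\ne0$. Let $\tau$ be a type of $N$ of least norm, and put $\gamma=\gamma(\tau)$.

The module $P$ of Proposition 3.3 b) maps onto $V$, so $P\otimes F_{ty}$ maps onto $N$. The functor $\operatorname{Hom}(\tau,\operatorname{Wh}\,\cdot)$ is exact and the edge map is natural. Hence $J(P\otimes F_{ty})\to J(N)$ is nonzero on the eigenspace $\gamma=|\gamma|^2$.

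This map is linear over $Z\otimes Z(\mathfrak m)$, where $Z$ acts on $P$. Therefore $J(P\otimes F_{ty})$ has a nonzero localization at some point $(y,\Lambda')$ with
$$\Lambda'\in W(1+t)y,\qquad (\Lambda',\gamma)=|\gamma|^2.$$
The same is then true of some $J(P)\otimes F_{ty}^a$. By (1.2) for $\mathfrak m$ and Proposition 3.3 b), there is $y'\in Wy$ such that $\Lambda'-y'$ is a weight of $F_{ty}$ and $(y',\gamma)\le0$. Since $|\Lambda'-y'|\le t|y|$, equality holds in the triangle inequality, and $\Lambda'=(1+t)y'$. Thus $|\gamma|^2\le0$. ∎

The trivial type need not have norm zero. We reduce to that case by passing to a Levi subalgebra. Put $\beta=\gamma(0)$; it is a rational vector.

**Theorem 4.2.** *Let $V\in\mathcal M$ be irreducible, with the trivial type and a rational infinitesimal character. This character can be written as $\beta+y$ with $y\perp\beta$. Let $t$ be large with $ty$ integral, and put $\Lambda=\beta+(1+t)y$. Then there is $F$, with all weights of length at most $t|y|$, such that $(V\otimes F)_\Lambda$ has a type in a bounded set depending only on the datum.*

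*Proof.* Take $\gamma=\beta$. By Proposition 3.3 a), $J(V)$ has an irreducible subquotient $V'$ with the type $0^\sharp$, and $\beta$ acts on $V'$ by $|\beta|^2$. So its infinitesimal character is $\beta+y$ with $y\perp\beta$.

We have $0^\sharp+\rho_{\mathfrak s^0}\in\beta+\Delta^0$. After twisting by the character $-\beta$ of $\mathfrak m$, Lemma 4.1 therefore applies to $V'$. It shows that $(J(V)\otimes E)_\Lambda$ has a type $\kappa$ with $\kappa+\rho_{\mathfrak s^0}\in\beta+\Delta^0$, where $E$ is the $\mathfrak m$-module with extremal weight $ty$.

We must return to $\mathfrak g$ without cancellation. We use the classification of projective functors [BG, Theorem 3.3] in the following form. For any finite-dimensional $\mathfrak m$-module $E$, the functor $(\,\cdot\otimes E)_\Lambda$ is a direct sum of indecomposable functors $\Theta_\xi$. The functor $\Theta_\xi$ starts at the infinitesimal character $\xi$. It occurs only if $\Lambda-\xi$ is a weight of $E$, and it does occur if $\Lambda-\xi$ is an extremal weight.

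Consider all $\xi\in W(\beta+y)$ such that $\Lambda-\xi$ is integral and $\Theta_\xi J(V)$ has the type $\kappa$. Choose one with $|\Lambda-\xi|$ minimal. Then $|\Lambda-\xi|\le t|y|$. Put $F=F_{\Lambda-\xi}$.

The type $\kappa$ occurs in $(J(V)\otimes F^a)_\Lambda$ for $a=(\Lambda-\xi,\beta)$. Suppose that it also occurs for $a'$, through some $\Theta_{\xi'}$. Then $\Lambda-\xi'$ is a weight of $F$, so $|\Lambda-\xi'|=|\Lambda-\xi|$ by minimality. This means that
$$(\beta+(1+t)y,\ \xi-\xi')=0 .$$
The difference $\xi-\xi'$ runs over a finite set. For large $t$ the equation therefore forces $(\beta,\xi-\xi')=0$, that is, $a'=a$.

So only one term of the filtration contributes, and $J((V\otimes F)_\Lambda)$ has the type $\kappa$. Now apply (3.2). ∎

## 5. Shift operators

Let $\mathbf H$ be the Zariski closure of $H$, and put $\mathcal U=\mathcal R/\mathcal Rj(\mathfrak h)$. A section of $\mathcal H=\operatorname{Ind}_H^G\omega$ is a function $f$ on $G$, and $\mathcal R$ acts on such functions by right derivatives and through their values. Then $j(\mathfrak h)f=0$. An element $D=\sum r_i\otimes v_i$ of $(\mathcal U\otimes F)^{\mathbf H}$ defines a $G$-equivariant operator
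$$(Df)(g)=\sum(r_if)(g)\otimes gv_i$$
from sections to $F$-valued sections. The two actions of $Z$ on $\mathcal U\otimes F$ correspond to $Dz$ and $zD$.

The components of these operators form the algebra $\mathcal D=(\mathcal U\otimes\mathbb C[\mathbf G])^{\mathbf H}$. It is the quantum Hamiltonian reduction of $D(\mathbf G)\otimes\mathcal A(\mathbb W)$ by a free action. In the Kazhdan filtration, $\mathfrak g_k$ has degree $2-k$ and $\mathbb W$ has degree $1$. For this filtration, $\operatorname{gr}\mathcal D$ is the ring of functions on the classical reduction $\mathbf G\times_{\mathbf S}\mathfrak q^*$; see [GG, L]. This variety is smooth, affine, irreducible and symplectic.

Hence $\mathcal D$ is a domain. It is also simple. Indeed, a nonzero ideal is $\mathbf G$-stable, and its graded ideal is Poisson, hence the unit ideal. One concludes because the filtration is bounded below on each isotypic component.

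Let $C\subset\mathfrak t_{\mathbb C}$ be an irreducible component of the zero set of the prime ideal $\ker(Z\to\mathcal D)$. The whole zero set is $WC$, and the spectrum of $\mathcal H$ lies in $\mathsf WC$.

The $Z\otimes Z$-module generated by an operator $D$ is finite over each factor. Since $\mathcal D$ is a domain, it is torsion-free over the image of each factor. So, by (1.2), its associated varieties are images of sets
$$\Gamma_\nu=\{(\xi,\xi+\nu):\ \xi\in C\},\qquad\text{where } C+\nu\subset WC. \tag{5.1}$$

Suppose from now on that $\mathcal H$ has a smooth vector $f\neq0$ with a rational infinitesimal character $\lambda$ for the right action of $Z$.

**Lemma 5.1.** *One has $C=\beta_0+\mathfrak a_{\mathbb C}$, where $\mathfrak a\subset\mathfrak t$ is a rational subspace, $\beta_0\in\mathfrak t$ is orthogonal to $\mathfrak a$, and $|\beta_0|\ge|\beta|$. The parameters of $\mathcal E(\mathfrak d)$ lie in $\mathsf W\mathfrak a_{\mathbb C}$.*

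*Proof.* Let $\mathfrak a$ be the span of the integral $\nu$ with $C+\nu=C$. Then $C+\mathfrak a_{\mathbb C}=C$, and the shifts allowed in (5.1) lie in finitely many cosets of $\mathfrak a$. So the infinitesimal characters in $\mathcal Df$ lie in finitely many affine subspaces of dimension $\dim\mathfrak a$.

If $\dim C>\dim\mathfrak a$, choose $z\in Z$ vanishing on these subspaces but not on $C$. Then $z^{k_0}$ kills $\mathcal Df$, although it is nonzero in $\mathcal D$. This contradicts simplicity. So $C$ is a translate of $\mathfrak a_{\mathbb C}$, and it contains a real point of $W\lambda$.

Proposition 3.3 a), applied to $N=\mathcal U$ and $\tau=0$, shows that $\prod_w((w\xi,\beta)-|\beta|^2)$ is zero in $\mathcal D$. Hence $C$ lies in a $W$-conjugate of $\beta+\beta^\perp$, and $|\beta_0|\ge|\beta|$.

Finally, let $l$ be a linear form vanishing on $\mathfrak a$. The element $\prod_wl(w\xi-\beta_0)$ is zero in $\mathcal D$. So its symbol $\prod_wl(w\xi)$ vanishes on the parameters of $\mathcal E(\mathfrak d)$. As $l$ is arbitrary, the last claim follows. ∎

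**Proposition 5.2.** *Let $\mathfrak a\ne0$, and let $\Sigma$ be a finite union of proper affine subspaces of $C$. For an unbounded set of $t>0$, there are an operator $D$ and a point $\lambda_t\in\mathfrak t\setminus\mathsf W\Sigma$ with the following properties.*

*a) $Df$ is nonzero and has the infinitesimal character $\lambda_t$.*

*b) The $Z\otimes Z$-module generated by $D$ is supported on sets $\Gamma_\nu$, for each of which there is $\xi_\nu\in W\lambda\cap C$ with*
$$\xi_\nu+\nu\in W\lambda_t,\qquad \nu=t(\xi_\nu-\beta_0)+o(t).$$

*Proof.* Put $V=\mathcal Rf$, and apply Theorem 4.2 to an irreducible quotient of $V$. By exactness, $(V\otimes F)_\Lambda$ has a bounded type. Hence $((V\otimes F)_\Lambda\otimes F_0)^{\mathbf H}$ contains a vector $u_1\neq0$, where $F_0$ is independent of $t$.

Choose $z\in Z$ vanishing on $\mathsf W\Sigma$ but not on $C$. By simplicity, $1=\sum a_iz^{k_0}b_i$ in $\mathcal D$. So $z^{k_0}b_iu_1\ne0$ for some $i$. By the bound on Jordan blocks, $b_iu_1$ has a component with an infinitesimal character $\lambda_t$ at which $z$ does not vanish.

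We have thus found a vector $u\neq0$ in $(V\otimes F\otimes F_1)^{\mathbf H}$, with $F_1$ independent of $t$. We may take it to be an eigenvector of the three successive actions of $Z$, with eigenvalues $(\lambda,\Lambda,\lambda_t)$. Taking $\mathbf H$-invariants is exact, so $u=Df$ for some $D\in(\mathcal U\otimes F\otimes F_1)^{\mathbf H}$.

As in (5.1), the associated varieties of $Z^{\otimes3}D$ are images of sets
$$\{(\xi,\ \xi+\nu_1,\ \xi+\nu):\ \xi\in C\},$$
with $|\nu_1|\le t|y|$, $\nu-\nu_1=O(1)$ and $C+\nu\subset WC$. Multiply $D$ by an element of $Z^{\otimes3}$ which equals $1$ at $(\lambda,\Lambda,\lambda_t)$ and kills the primary components missing this point. This does not change $Df$.

For each remaining component there is $\xi\in W\lambda\cap C$ with $|\xi+\nu_1|=|\Lambda|$ and $\xi+\nu\in W\lambda_t$. Hence
$$2(\xi,\nu_1)=|\Lambda|^2-|\lambda|^2-|\nu_1|^2\ge2t|y|^2 .$$
The component of $\nu$ orthogonal to $\mathfrak a$ is bounded. Therefore
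$$(\xi-\beta_0,\nu)\ge t|y|^2-O(1),\qquad |\nu|\le t|y|+O(1),\qquad |\xi-\beta_0|\le|y|,$$
where the last inequality follows from $|\beta_0|\ge|\beta|$. These three inequalities give $|\nu/t-(\xi-\beta_0)|\to0$. ∎

## 6. Spectral measures

We first remove the oscillation from the matrix coefficients of $\omega$. Embed $Sp(\mathbb W)\ltimes\mathrm{Heis}(\mathbb W)$ in $Sp(\mathbb W\oplus\mathbb R^2)$, and let $\Omega$ be the Weil representation of the latter group, twisted by the same locally constant character as $\omega$. Restricted to $H$, it is the integral over $x_0\in\mathbb R$ of the conjugates of $\omega$ by $x_0^h$. Therefore
$$\mathcal H'=\operatorname{Ind}_H^G\Omega\cong\mathcal H\otimes L^2(\mathbb R).$$
The representations $\mathcal H$ and $\mathcal H'$ have the same atoms. The operators of Section 5 act on the first factor. After multiplication by a power of $x_0$, which is injective and commutes with $G$, they become polynomial differential operators on $\Omega$-valued functions on $G$. We always make this multiplication.

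A *test function* is a smooth map $\Phi$ from $G$ to the Schwartz space $\Omega^\infty$, with all derivatives $O(\|g\|^{-m})$. The order $m$ is taken as large as needed. The map
$$\operatorname{av}\Phi(g)=\int_H\Omega(b)\Phi(gb)\,db$$
is a $G$-map from test functions to $\mathcal H'$. Fix a lift of $D$ to $\mathcal R\otimes F$, and let $D^*$ be its formal adjoint on $G$. For a smooth vector $f$, we then have
$$\langle Df,\Phi\rangle=\langle f,\operatorname{av}D^*\Phi\rangle .$$

We call $\Phi$, and also $\operatorname{av}\Phi$, *algebraic* if $\Phi$ is a finite sum of terms $P(g)\|g\|^{-2k}v$, with $P$ a polynomial and $v$ a Hermite function. Such functions are $K$-finite, and they are preserved by $U(\mathfrak g)$ and by the $D^*$. By the Stone–Weierstrass theorem, they separate the vectors of $\mathcal H'$ and also the sections $Df$.

The function $\langle\Omega(b)v,v'\rangle$ is a Gaussian integral, hence semialgebraic in $b$. So the matrix coefficient of two algebraic vectors is an absolutely convergent integral over $G\times H$ of a semialgebraic function.

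We need the multipliers of Arthur [A], in the form given by Delorme [D]:
$$\mathsf E_x(\xi)=\sum_{\sigma\in\mathsf W}e^{(\sigma\xi,x)},\qquad x\in\mathfrak t .$$

**Lemma 6.1.** *For a $K$-finite smooth vector $\phi$ of a unitary representation $\pi$, the vector $\mathsf E_x\phi$ is a finite sum of integrals $\int a(e^x,p)\,\pi(g(e^x,p))\phi'\,dp$. Here $p$ runs over a compact group, $\phi'\in U(\mathfrak g)\phi$, and $a$, $g$ are smooth and semialgebraic. In particular, $\mathsf E_x$ preserves $K$-finite test functions.*

*Proof.* Let $G_c$ be the compact form of $\mathbf G$ containing $K$. By Mostow's decomposition, each element of $\exp(i\mathfrak g_c)$ is uniquely $kgk$, with $k\in\exp(i\mathfrak k)$ and $g\in G$ positive definite. Both factors depend on it analytically and semialgebraically.

Let $\mathsf p$ be the projection onto the $K$-types of $\phi$. Write $ce^xc^{-1}=kgk$, and integrate $\pi(k)\mathsf p\,\pi(g)\pi(k)\phi$ over $c\in G_c$. In an irreducible representation, the result is analytic in $x$. Its Taylor series is $\sum\frac1{n!}\int(\operatorname{Ad}_cx)^ndc\cdot\phi$, whose coefficients lie in $Z$. Evaluating them on finite-dimensional representations, we see that the integral acts by the normalized Weyl character. This character is a constant times
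$$\frac{\sum_w\operatorname{sgn}(w)e^{(w\xi,x)}}{\prod_{\alpha>0}(\xi,\alpha)\,\sinh((\alpha,x)/2)} .$$
Multiply by the product of the hyperbolic sines, apply $\prod_{\alpha>0}\partial_\alpha$, and sum over $\mathsf W/W$. This gives $\mathsf E_x$. ∎

**Theorem 6.2.** *On the support of the spectral measure of an algebraic vector $\phi$, the real part $\operatorname{Re}\xi$ takes finitely many values, all rational.*

*Proof.* Lift the spectral measure to a $\mathsf W$-invariant measure $\mathsf m$ on $\mathfrak t_{\mathbb C}$. All its moments are finite. The real parts on its support are bounded, as they always are for unitary representations containing a given $K$-type.

The function $n(x)=\int e^{(\xi,x)}d\mathsf m$ is proportional to $\langle\mathsf E_x\phi,\phi\rangle$. Fix a rational basis of $\mathfrak t$. For each orthant $O$, put
$$\Psi_O(\xi)=\int_On(x)e^{-(\xi,x)}dx .$$
By Lemma 6.1, this is the integral of a semialgebraic function times complex powers of semialgebraic functions. It converges absolutely in a tube.

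Resolution of singularities turns it into a finite sum of monomial integrals over cubes, as in [At]. Integration by parts then continues it meromorphically. Over any ball of real parts, $\Psi_O$ becomes holomorphic and of polynomial growth after multiplication by a product of rational affine-linear functions. For a Paley–Wiener function $k$, up to a constant,
$$\int k\,d\mathsf m=\sum_O\int_{\xi_O+i\mathfrak t}k\,\Psi_O\,d\xi .$$
Fix a ball containing the points $\xi_O$ and all real parts of the support. Only finitely many polar hyperplanes meet it, and we take the $\xi_O$ off these hyperplanes.

Let $\xi_0\in\operatorname{supp}\mathsf m$ and $c=\operatorname{Re}\xi_0$. Let $c'$ be the point nearest to $0$ in the intersection of the polar hyperplanes through $\xi_0$, with $c'=0$ if there are none. This intersection contains $c$. So it suffices to prove that $|c|\le|c'|$, for then $c=c'$.

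Choose a polynomial $p$ with $p(\xi_0)\ne0$, which cancels all the other poles and vanishes on $\mathsf W\xi_0\setminus\{\xi_0\}$. The remaining hyperplanes contain $c'$ but not $\xi_O$. So for the integrand $pk\Psi_O$ we can move each contour along the segment towards $c'$, as close to $c'$ as we like. Put $q=\sum_\sigma p\circ\sigma$. For invariant $k$ and every $\epsilon>0$, we obtain
$$\Big|\int qk\,d\mathsf m\Big|\le C_\epsilon\sup_{|\operatorname{Re}\xi|\le|c'|+\epsilon}(1+|\xi|)^{d}\,|k(\xi)|$$
for some $d$.

Put $k^*(\xi)=\overline{k(\bar\xi)}$. By (1.1), $k^*=\bar k$ on the support. Apply the estimate to $q^*(kk^*)^r$ and let $r\to\infty$. Since $q(\xi_0)\neq0$ and $\mathsf m$ is positive,
$$|k(\xi_0)|\le\sup_{|\operatorname{Re}\xi|\le|c'|+\epsilon}|k(\xi)| .$$
Now take $k=k_1\mathsf E_{sc}$, with $k_1$ invariant and $k_1(\xi_0)\ne0$. As $s\to\infty$, the left side grows like $e^{s|c|^2}$, while the right side is $O(e^{s|c|(|c'|+\epsilon)})$. Hence $|c|\le|c'|$. ∎

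For $c\in\mathfrak t$, put
$$\Pi(c)=\{\tfrac12(c'+\sigma c'):\ c'\in\mathsf Wc,\ \sigma\in\mathsf W\}.$$
This set is finite. Each of its points either lies in $\mathsf Wc$ or is shorter than $c$.

**Corollary 6.3.** *Given $\lambda\in\mathfrak t_{\mathbb C}$ and finitely many algebraic vectors $\phi$, there is $p\in Z^+$ with $p(\lambda)\ne0$ such that the spectra of all the $p\phi$ have real parts in $\Pi(\operatorname{Re}\lambda)$.*

*Proof.* By (1.1) and Theorem 6.2, the spectra lie in finitely many subspaces $c+\ker(\sigma+1)_{\mathbb C}$, with $\sigma c=c$ and $c$ the real part. Let $p$ vanish on those which miss $\mathsf W\lambda$. If such a subspace contains $\lambda'\in\mathsf W\lambda$, then $c=\frac12(\lambda'+\sigma\lambda')$. ∎

A function is *constructible* if it is a sum of products of globally subanalytic functions and their logarithms. We use three properties of this class.

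- It is closed under integration with parameters [CM, Theorem 1.3].
- In one variable, a constructible function has a convergent expansion at infinity in terms $T^\kappa(\log T)^k$, with $\kappa\in\mathbb Q$ and $k\in\mathbb N$. So if it is bounded, it has a limit, and the error is $O(T^{-\epsilon})$.
- It is closed under pointwise limits as $T\to\infty$. Indeed, beyond a subanalytic bound the $T$-derivative is constructible, and it is eventually of constant sign. So the limit is a value of the function plus an integral.

**Proposition 6.4.** *Let $f\ne0$ be the projection of an algebraic vector $\phi$ onto the eigenspace of an atom $\lambda$. Then $\lambda$ is rational. Moreover, there are smooth vectors $f_R$, for $R\ge2$, and $\epsilon>0$ such that*
$$\|f-f_R\|=O(R^{-\epsilon}),\qquad \|Df_R\|\le R^{O(1)}$$
*for each operator $D$ of Section 5.*

*Proof.* Write $\lambda=c+iv_0$. By Theorem 6.2, $c$ is rational. By Corollary 6.3, we may assume that the spectrum of $\phi$ has real parts in $\Pi(c)$. For rational $e\in\mathfrak t$, put
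$$m_{e,s}=\lim_{s'\to\infty}e^{-(c,\,s'c+se)}\,\mathsf E_{s'c+se}.$$
The convergence is bounded on the spectrum of $\phi$. The limit equals $\sum_{\sigma c=c}e^{is(\sigma v,e)}$ at the points $c+iv$, and vanishes where the real part is shorter than $c$.

By Lemma 6.1, the pairings of $m_{e,s}\phi$ with algebraic vectors are constructible in $\exp s$. They are bounded, so $m_{e,s}\phi$ converges weakly as $s\to\infty$. Pairing with $f$, we see that $\sum e^{is(\sigma v_0,e)}$ converges. This holds for all $e$, so $v_0=0$.

The weak limit equals the Cesàro limit, which is given by the multiplier $\#\{\sigma:\sigma c=c,\ (\sigma v,e)=0\}$. Take the product of these multipliers over sufficiently many $e$ in general position. It vanishes unless $v=0$. A product of multipliers $\mathsf E_x$ is a sum of such multipliers. Thus $f$ is an iterated weak limit of combinations of the vectors $\mathsf E_x\phi$, with parameters entering semialgebraically through $\exp x$.

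Choose a semialgebraic section $\mathsf s$ of $G\to G/H$ taking values of minimal norm in each coset. It identifies $\mathcal H'$ with $L^2(G/H)\otimes\Omega$. Let $\mathsf H\ge0$ be the number operator of the Hermite basis, and put
$$Q_R=1_{\{\|\mathsf s\|\le R\}}\otimes(1-1/R)^{\mathsf H}.$$
These are positive contractions tending strongly to $1$. By Mehler's formula, $\langle Q_R\pi(g)\phi,\pi(g')\phi'\rangle$ is constructible in $(R,g,g')$ for algebraic $\phi,\phi'$. Passing to the iterated limits, $\langle Q_Rf,f\rangle$ is constructible in $R$. Hence
$$\|f-Q_Rf\|^2\le\langle(1-Q_R)f,f\rangle=O(R^{-2\epsilon}).$$

Let $\delta_R$ be a smooth approximate identity of radius $1/R$ on $G$, and put $f_R=\pi(\delta_R)Q_Rf$. Since $f$ is a smooth vector, the first estimate follows.

For the second, write $D$ as a sum of products of left derivatives, polynomials on $G$ and elements of the Weyl algebra. Evaluate $Df_R$ at the points of the section. The derivatives fall on $\delta_R$. The polynomials are evaluated at points of norm $O(R)$. The elements of the Weyl algebra are applied to $\Omega(b)(1-1/R)^{\mathsf H}$, with $\|b\|\le R^{O(1)}$. Each of these costs at most a power of $R$. ∎

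## 7. Translation of atoms

**Theorem 7.1.** *Let the representation $\mathcal H$ of a basic datum have an atom $\lambda$. Then $\lambda$ is rational, so Lemma 5.1 applies. Suppose that $\mathfrak a\ne0$, and let $\Sigma$ be a finite union of proper affine subspaces of $C$. Then $\mathcal H$ has a sequence of real atoms $\lambda_t\notin\mathsf W\Sigma$, with $t\to\infty$, such that*
$$\lambda_t/t\to\xi_1-\beta_0\quad\text{for some }\xi_1\in\mathsf W\lambda\cap C .$$

*Proof.* Take $f\in\mathcal H'$ as in Proposition 6.4. Applying an element of $Z$ to $\phi$, we may assume that $f$ has an infinitesimal character, which we again call $\lambda$. Add to $\Sigma$ the fixed set in $C$ of each $\sigma\in\mathsf W$ that does not fix $C$ pointwise.

Take $D$ and $\lambda_t$ from Proposition 5.2, with $t$ large. Note that $\lambda_t\ne0$, since $-1\in\mathsf W$. By part b) of that proposition, it only remains to prove that $\lambda_t$ is an atom. Suppose that it is not.

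Choose an algebraic $F$-valued test function $\Phi$ with $\langle Df,\Phi\rangle\ne0$. By Corollary 6.3, we may assume that the spectrum of $\operatorname{av}\Phi$ has real parts in $\Pi(\lambda_t)$. Put
$$\Phi_s=\mathsf E_{s\lambda_t}\Phi\,/\,\mathsf E_{s\lambda_t}(\lambda_t),\qquad v_s=\operatorname{av}D^*\Phi_s\qquad(s\ge0).$$
The denominator is at least $e^{s|\lambda_t|^2}$. The numerator solves the equation
$$\prod_{\sigma\in\mathsf W}\big(\partial_s-(\sigma\xi,\lambda_t)\big)\,\mathsf E_{s\lambda_t}\Phi=0, \tag{7.1}$$
whose coefficients and initial data lie in $Z^+$. Since $Df$ is an eigenfunction with eigenvalue $\lambda_t$, uniqueness for this equation gives
$$\langle f,v_s\rangle=\langle Df,\Phi_s\rangle=\langle Df,\Phi\rangle\ne0\quad\text{for all }s. \tag{7.2}$$
We shall show that the left side tends to zero.

*Decay of $\operatorname{av}\Phi_s$.* Let $\xi\in C$ be a point of the spectrum of $\operatorname{av}\Phi$ with $|\operatorname{Re}\xi|=|\lambda_t|$. Then $\operatorname{Re}\xi\in\mathsf W\lambda_t$. The element $\sigma$ of (1.1) fixes $\operatorname{Re}\xi$, so it fixes $C$ pointwise by the choice of $\Sigma$. Hence $\operatorname{Im}\xi=0$, and $\xi\in\mathsf W\lambda_t$. By assumption this set has measure zero. All other real parts are strictly shorter and finite in number. Thus, for some $\kappa>0$,
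$$\|\operatorname{av}\Phi_s\|=O(e^{-\kappa s}). \tag{7.3}$$

*Growth of $v_s$.* Put $\tilde v_s=\operatorname{av}D^*\mathsf E_{s\lambda_t}\Phi$. Combine (7.1) with Proposition 5.2 b). The annihilator of $\tilde v_s$ in $Z^+[\partial_s]$ contains a monic element, of order $d$ say. Its zero set lies in the image of
$$\{(\xi,\ (\sigma(\xi+\nu),\lambda_t)):\ \xi\in C,\ \sigma\in\mathsf W\},$$
where $\nu$ runs over the shifts of $D$.

Disintegrate $\mathcal H'$ over the spectrum of $Z^+$. In almost every fibre, $\tilde v_s$ solves an equation with constant coefficients, of order at most $d$. The roots of this equation are among the numbers $(\sigma(\xi+\nu),\lambda_t)$, where $\xi\in C$ represents the fibre.

The $d$ initial derivatives of $\tilde v_s$ are algebraic vectors. Choose $p$ for them and for $\lambda$ by Corollary 6.3, and replace $D$ by $Dp/p(\lambda)$. This does not change $Df$. Now only fibres with $c=\operatorname{Re}\xi\in\Pi(\lambda)\cap C$ occur.

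For such $c$ we have $|c-\beta_0|\le|\xi_\nu-\beta_0|$. If $c\ne\xi_\nu$, then $(c-\xi_\nu,\ \xi_\nu-\beta_0)<0$. The set $\Pi(\lambda)$ is finite and independent of $t$, and $\nu=t(\xi_\nu-\beta_0)+o(t)$. So for large $t$ we have $(c,\nu)\le(\xi_\nu,\nu)$. Together with $|c|\le|\xi_\nu|$, this gives
$$|c+\nu|\le|\xi_\nu+\nu|=|\lambda_t| .$$
Hence all the roots have real part at most $|\lambda_t|^2$, and their size is $O(1+|\xi|)$. Newton's interpolation formula bounds the solution by $(1+s)^d(1+|\xi|)^de^{s|\lambda_t|^2}$ times its initial data, up to a constant. The initial data are smooth vectors, so integration over the spectrum gives
$$\|v_s\|=O((1+s)^d). \tag{7.4}$$

*Conclusion.* By (7.3), (7.4) and Proposition 6.4, there is $b>0$ such that
$$|\langle f,v_s\rangle|\le\|f-f_R\|\,\|v_s\|+\|Df_R\|\,\|\operatorname{av}\Phi_s\|=O\big(R^{-\epsilon}(1+s)^d+R^be^{-\kappa s}\big).$$
Take $R=e^{\kappa s/2b}$. The right side tends to zero, which contradicts (7.2). ∎

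## 8. Ellipticity

The following lemma is a semiclassical form of the theorem of Harris and Weich on wave front sets [HW]. We include a proof, because we need it without an invariant measure.

**Lemma 8.1.** *Let $\pi_t$, with $t\to\infty$, be irreducible unitary representations weakly contained in $L^2(G/H)$. Suppose that their infinitesimal characters satisfy $\lambda_t/t\to\zeta$. Then $\zeta$ is a limit of parameters of elements of $\mathfrak h^\perp$.*

*Proof.* Let $v_t$ be a unit vector in a lowest $K$-type of $\pi_t$. The highest weight of this type is $O(t)$. This follows from [V], or from Proposition 3.3 a) with $\mathfrak s=\mathfrak k$ and $\ell=0$. Nelson's estimates for the Laplacian then give $\|Y_1\cdots Y_kv_t\|=O(t^k)$ for $Y_i\in\mathfrak g$.

So a subsequence of the functions $\langle\pi_t(\exp(Y/t))v_t,v_t\rangle$ converges in $C^\infty(\mathfrak g)$. The limit is positive definite on the additive group $\mathfrak g$, so it is the Fourier transform of a probability measure. The moments of the invariant polynomials show that this measure is carried by the elements with parameter $\zeta$. It suffices to prove that its support lies in the closure of $G\cdot\mathfrak h^\perp$.

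Let $\eta_0$ be at distance at least $2r$ from this closure, and let $a$ be a smooth function supported in the ball of radius $r$ about $\eta_0$. With a cutoff $\chi$ equal to $1$ near $0$, put
$$I_t=\int\hat a(Y)\,\chi(Y/\sqrt t)\,\pi(\exp(Y/t))\,dY .$$
For each $x\in G/H$, there is a unit vector $Y_x$ in the isotropy algebra with $(\eta,Y_x)\ge r$ on $\operatorname{supp}a$. So $\hat a=\partial_{Y_x}b_x$, with $b_x$ in a bounded subset of the Schwartz space.

For a half-density $v$, the function $Y\mapsto(\pi(\exp(Y/t))v)(x)$ is killed by a first-order operator of the form $\partial_{Y_x}+O((1+|Y|)/t)$, uniformly in $x$. Integrating by parts, we get for every $k$
$$|I_tv(x)|\le\frac{C_k}t\int(1+|Y|)^{-k}\,|(\pi(\exp(Y/t))v)(x)|\,dY .$$
Thus $\|I_t\|=O(1/t)$ on $L^2(G/H)$, and therefore also in $\pi_t$. So the integral of $a$ against the limit measure is zero. ∎

**Main Theorem.** *Let $H\subset G$ be a closed subgroup with finitely many components and with an algebraic Lie algebra.*

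*a) Suppose that $L^2(G/H)$ has an irreducible subrepresentation. Then its infinitesimal character is rational, and the weakly elliptic elements have nonempty interior in $\mathfrak h^\perp$.*

*b) Suppose that $G/H$ has an invariant measure and that $\mathfrak h\ne\mathfrak g$. Then the following are equivalent:*

*(i) $G/H$ has a discrete series representation;*

*(ii) $G/H$ has infinitely many inequivalent ones;*

*(iii) the elliptic elements have nonempty interior in $\mathfrak h^\perp$.*

*Proof.* a) Since $L^2(G/H)\subset L^2(G/H^\circ)$, we may assume that $H$ is connected. Let $\mathcal N$ be the union of the sets $\mathsf W\mathfrak b_{\mathbb C}$, over those rational subspaces $\mathfrak b\subset\mathfrak t$ for which $\mathsf W\mathfrak b_{\mathbb C}$ does not contain all parameters of $\mathfrak h^\perp$. A vector space is not a countable union of proper subvarieties, so Theorem 2.2 applies. It gives a basic datum $\mathfrak d$ for a Levi subgroup $L$.

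Unitary parabolic induction preserves infinitesimal characters. So $\mathcal H(\mathfrak d)$ has an atom conjugate to the given one, and this atom is rational by Theorem 7.1.

Let $C=\beta_0+\mathfrak a_{\mathbb C}$ be the affine space of $\mathfrak d$. By Lemma 5.1, the parameters of $\mathcal E(\mathfrak d)$ lie in $\mathsf W\mathfrak a_{\mathbb C}$. They do not all lie in $\mathcal N$. Hence $\mathsf W\mathfrak a_{\mathbb C}$ contains all parameters of $\mathfrak h^\perp$. If $\mathfrak a=0$, all elements of $\mathfrak h^\perp$ are nilpotent, and we are done.

Let $\mathfrak a\ne0$. Call $\zeta\in\mathfrak a$ *generic* if, whenever $\zeta\in\sigma'\mathfrak a$ and $\sigma\zeta=\zeta$ with $\sigma,\sigma'\in\mathsf W$, the element $\sigma$ fixes $\sigma'\mathfrak a$ pointwise. The other points lie in finitely many proper subspaces of $\mathfrak a$.

Apply Theorem 7.1 twice. The first application, with $\Sigma$ the translate of these subspaces by $\beta_0$, gives an atom such that $\xi_1-\beta_0$ is generic for all its representatives $\xi_1\in C$. The second gives atoms $\lambda_t$ with $\lambda_t/t\to\zeta$, where $\zeta$ is generic. Inducing to $G$, we get irreducible representations with these infinitesimal characters, weakly contained in $L^2(G/H)$.

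By Lemma 8.1, the elements of $\mathfrak h^\perp$ whose parameter $\zeta'$ is close to $\zeta$ form a nonempty open set. For such an element, $\zeta'\in\sigma'\mathfrak a_{\mathbb C}$ and $\sigma\zeta'=\bar\zeta'$ for some $\sigma,\sigma'\in\mathsf W$. If $\zeta'$ is close enough to $\zeta$, these relations force $\zeta\in\sigma'\mathfrak a$ and $\sigma\zeta=\zeta$. So $\sigma$ fixes $\sigma'\mathfrak a$ pointwise, and $\zeta'$ is real.

b) When there is an invariant measure, the semisimple elements contain a dense open subset of $\mathfrak h^\perp$. This is a theorem of Knop; see [HO, Theorem 1.2]. So a) shows that (i) implies (iii). The implication from (iii) to (ii) is [HO, Theorem 1.7], and (ii) trivially implies (i). ∎

The theorem answers Question 1 of [HO] affirmatively. It contains the conjecture of [KKOS1] for unimodular real spherical spaces, and both of Kobayashi's conjectures for algebraic reductive $H$. The rationality statement extends the reality theorem of [KKOS1] beyond spherical spaces.

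Part b) fails without an invariant measure. For instance, if $P$ is a proper parabolic subgroup, then $L^2(G/P)$ has finite length and $\mathfrak p^\perp$ consists of nilpotent elements. I expect the converse of a) to hold for all algebraic $H$, but have not proved it. The method also does not list the discrete series of a given space. That would require knowing exactly where the inward shifts vanish.
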